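\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\newtheoremstyle{thm}{1em}{3pt}{\itshape}{}{\bf}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{1em}{3pt}{}{}{\bf}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{dfn}
\newtheorem*{dfn*}{Definition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{subsection}
\newcommand{\para}{\par\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection.}\ }
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}\newcommand{\FF}{\mathscr{F}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\MS}{\mathrm{SS}}\newcommand{\ms}{\mathrm{ss}}
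\newcommand{\Ct}{\mathrm{Ct}}\newcommand{\IC}{\mathrm{IC}}\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Nonlinear Fourier transforms over finite fields.\\
{\normalsize --- Quantized contact transformations and an application to
arithmetic $\mathscr{D}$-modules}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a Fourier transform, at almost every prime, to each polynomial
symplectomorphism of $\A^{2n}$ over a number field. It is an exact,
weight-preserving autoequivalence of $\ell$-adic sheaves, and of arithmetic
$\mathscr{D}$-modules with Frobenius structure, on $\A^n$ over the residue field.
These transforms compose as the symplectomorphisms do. On trace functions they
give unitary operators which are independent of $\ell$ and extend the Weil
representation. No generating function is used: the kernel is built by microlocal
sheaf theory over $\C$, and is arithmetic because its microsupport determines it.
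\end{abstract}

\tableofcontents

\section*{Introduction}
The purpose of this paper is to quantize polynomial contact transformations over
finite fields. Over $\C$, microlocal analysis rests on two facts \cite{SKK}. A
$\mathscr{D}$-module can be localized on the cotangent bundle, where its support
is the characteristic variety. Moreover, a contact transformation $\varphi$ can be
quantized locally, which gives an equivalence $\Phi$ with
\begin{equation*}
 \mathrm{Supp}(\Phi\mathscr{M})=\varphi(\mathrm{Supp}\,\mathscr{M}).
\end{equation*}
Abe \cite{Ab1} constructed the microlocalization of arithmetic
$\mathscr{D}$-modules and established the first fact on curves. In \cite{AM} this
was combined with one global quantized transformation, the Fourier transform of
\cite{Hu}, to prove the product formula for $p$-adic epsilon factors. That formula
led to the Langlands correspondence for isocrystals \cite{Ab2} and to crystalline
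companions. Here we take up the second fact, in its global form.

Let $X:=\A^n$, and let $J:=\A^{2n+1}$ have coordinates $(x,y,t)$ and contact form
$\alpha:=dt+y\,dx$. For a field $k$ of characteristic $0$, let $\Ct(k)$ be the
group of polynomial automorphisms of $J_k$ preserving $\alpha$. Its elements have
the form
\begin{equation*}
 \varphi(x,y,t)=\bigl(\bar\varphi(x,y),\,t+h(x,y)\bigr),
\end{equation*}
and $\varphi\mapsto\bar\varphi$ makes $\Ct(k)$ a central extension by $k$ of the
group of polynomial symplectomorphisms of $\A^{2n}_k$. Three kinds of elements have
a familiar action on sheaves over a finite field:
\begin{itemize}
 \item an automorphism of $X$ acts by direct image;
 \item the shear $(x,y,t)\mapsto(x,y-df,t+f(x))$ acts by tensor product with the
 Artin--Schreier sheaf $\cL_\psi(f)$;
 \item the map $(x,y,t)\mapsto(y,-x,t+xy)$ acts by the Fourier transform
 \cite{Lau}, \cite{Hu}.
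\end{itemize}
We call these {\em classical}. Those with $\bar\varphi$ linear give the Weil
representation and its geometric form \cite{GH}.

Two earlier lines of work should be mentioned. Belov-Kanel and Kontsevich
\cite{BK} proposed that all polynomial symplectomorphisms can be quantized, and
Kontsevich \cite{Ko} expects the resulting kernels to be of exponential-motivic
nature, which would give them realizations over finite fields. Dodd \cite{Do}
solved the quantization problem for algebraic $\mathscr{D}$-modules in
characteristic $0$, by constructing Morita autoequivalences of the Weyl algebra.
On the topological side, Guillermou, Kashiwara and Schapira \cite{GKS}, following
Tamarkin \cite{Ta}, quantized real homogeneous Hamiltonian isotopies by sheaves.
Neither construction gives an object over a finite field.

The difficulty is that there is no formula to reduce modulo $p$. For $n\geq2$ we
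have no way to write a given $\varphi$ in terms of classical elements, nor a
description of the relations among these. Our main result is the following (cf.\
Theorems \ref{mainl} and \ref{mainp}).

\begin{thm*}
Let $k$ be a number field and $\varphi\in\Ct(k)$. For almost all finite places $v$
of $k$ the following holds. Let $\F$ be a finite extension of the residue field,
$p$ its characteristic, and $\psi$ a non-trivial character of $\F$. Let $D_\ell$ be
the bounded derived category of constructible $\Qb_\ell$-sheaves on $X_\F$ if
$\ell\neq p$, and of overholonomic $F$-$\mathscr{D}^\dag$-modules if $\ell=p$. For
every prime $\ell$ there is an integral transform
$\FF_\varphi\colon D_\ell\to D_\ell$, canonical up to a constant twist, such that:
\begin{enumerate}
 \item[(i)] $\FF_\varphi$ is a t-exact equivalence, and preserves pure objects of
 the heart and their weights.
 \item[(ii)] It acts on trace functions by a unitary operator $U_\varphi$ on
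 $\C[\F^n]$. Up to a scalar, $U_\varphi$ is independent of $\ell$ and has entries
 in $\Q(\mu_p)$.
 \item[(iii)] For $\varphi'\in\Ct(k)$ and almost all $v$, we have
 $\FF_\varphi\circ\FF_{\varphi'}\cong\FF_{\varphi\varphi'}$ up to a constant twist.
 \item[(iv)] For classical $\varphi$, it is the functor listed above.
\end{enumerate}
\end{thm*}

In particular, the Weil representations of the groups $\mathrm{Sp}_{2n}(\F_p)$
extend to a homomorphism
\begin{equation*}
 \mathrm{Aut}(\A^{2n}_\Q,dy\wedge dx)\longrightarrow
 \prod_p\mathrm{PU}(\C[\F_p^n])\Big/\bigoplus_p\mathrm{PU}(\C[\F_p^n]).
\end{equation*}
One cannot ask for an action of the symplectomorphisms over a fixed $\F_p$
satisfying (iv): the shear by $f=x_1^p$ is trivial modulo $p$, but $\cL_\psi(f)$ is
not. Two things are not proved here. We do not show that the kernels are of
geometric origin, and we establish the transport of microsupports over $\C$ only.

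The proof has three steps. First, a polynomial contact isotopy is complete on
$\{\tau\neq0\}$, although it need not extend to $\tau=0$. We quantize it on larger
and larger balls by \cite{GKS} and glue. Secondly, we show that the resulting
transcendental kernel is equivalent to an algebraically constructible perverse
sheaf, which is characterized by its characteristic cycle. Thirdly, this
characterization is used to reduce modulo $p$ and to identify all companions. The
idea that rigidity forces arithmeticity is due to Simpson \cite{Si}, and that of
lifting companions back to characteristic $0$ to Esnault and Groechenig \cite{EG}.

The paper is organized as follows. In \S1 we prove two lemmas on microsupports. The
kernel is constructed in \S2, and its algebraicity and uniqueness are proved in
\S3. In \S4 we reduce it modulo $p$ and prove the theorem for $\ell\neq p$. The last
section treats arithmetic $\mathscr{D}$-modules.

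\subsection*{Conventions}
All functors are derived. We denote by $\pi$ any projection forgetting the
coordinate $t$, and by $\tau$ the dual coordinate. The real cotangent bundle of a
complex manifold is identified with the holomorphic one by taking real parts. We
fix isomorphisms $\iota\colon\Qb_\ell\cong\C$, and use them for weights and trace
functions. Trace functions are considered over all finite extensions of the base
field. A {\em constant twist} is the tensor product with a rank one object coming
from that field.

\section{Preliminaries on microsupports}

\para\label{facts}
Let $E$ be a field of characteristic $0$. For a manifold $M$, let $D(M)$ be the
unbounded derived $\infty$-category of sheaves of $E$-vector spaces. We use the
following results of \cite{KS}; see \cite{RS} and \cite{GV} for their extension to
unbounded complexes.
\begin{itemize}
 \item The microsupport estimates for proper direct images and for submersions
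 \cite[5.4.4, 5.4.5]{KS}.
 \item Every covector in $\MS(f^{-1}F)$, resp.\ $\MS(F\otimes G)$, is a limit of
 pull-backs of covectors in $\MS(F)$, resp.\ of sums of covectors in $\MS(F)$ and
 $\MS(G)$, taken at converging base points \cite[6.4.4, 6.4.5]{KS}.
 \item If a function vanishes on $\MS(F)$ in an open set, then $\MS(F)$ is stable
 there under its Hamiltonian flow \cite[6.5.2, 6.5.4]{KS}.
\end{itemize}
Moreover, the sheaves with microsupport in a given closed conic set are stable under
limits and colimits, and their inclusion has a left adjoint (cf.\ \cite{GV},
\cite{Ku}).

Let $\Omega\subset T^*M$ be open and conic, and let $W$ be a manifold. We say that
$F\in D(M\times W)$ is {\em $\Omega$-negligible} if $\MS(F)$ does not meet
$\Omega\times T^*W$.

\begin{lem}\label{param}
The $\Omega$-negligible sheaves are stable under colimits, under tensor product with
sheaves coming from $W$, and under $(\id\times g)^{-1}$ and $(\id\times g)_!$ for
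any $C^\infty$ map $g$ of parameter manifolds.
\end{lem}
\begin{proof}
The limits in \ref{facts} do not leave the closed set
$(T^*M\setminus\Omega)\times T^*W$. This settles everything except direct images.
For these, write $F$ as the colimit of the sheaves $F\otimes E_{M\times W'}$ with
$W'$ open and relatively compact, and use the estimate for proper maps.
\end{proof}

\begin{lem}\label{const}
Let $L\in D(M\times\R)$, let $(s,\sigma)$ be the coordinates of $T^*\R$, and let
$q\colon M\times\R\to M$ be the projection. Assume that $\sigma=0$ on
$\MS(L)\cap(\Omega\times T^*\R)$. Then $q_!L$ is isomorphic to
$L|_{M\times\{s\}}[-1]$ modulo $\Omega$-negligible sheaves, for every $s$.
\end{lem}
\begin{proof}
Fix $a\in\R$ and put $Z:=\{(s,b)\mid a<s\leq b\}$. The covectors of $\MS(E_Z)$ have
the form $-(\lambda+\mu)\,ds+\mu\,db$ with $\lambda,\mu\geq0$. By the hypothesis,
the same is true for the $(s,b)$-component of any covector of $\MS(L\otimes E_Z)$
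above $\Omega$. Let $C\in D(M\times\R_b)$ be the direct image of $L\otimes E_Z$
along $s$. This map is proper on the support, and $\lambda+\mu=0$ forces $\mu=0$.
So the $db$-component vanishes on the part of $\MS(C)$ above $\Omega$, and this part
is invariant under translation in $b$. It is empty for $b<a$, hence $C$ is
negligible.

By Lemma \ref{param}, $q_!(L\otimes E_I)$ is negligible for $I=(a,b]$. The same
holds for $I=[a,b)$ by symmetry, and for closed half-lines by passing to the
colimit. Therefore both $E_{(s-1,s)}\to E_\R$ and $E_{\{s\}}[-1]\to E_{(s-1,s)}$
induce morphisms with negligible cones.
\end{proof}

\para\label{conv}
For $G\in D(Y\times\C)$, put $\ms(G):=\MS(G)\cap\{\tau\neq0\}$. We say that $G$ is
{\em null} if $\ms(G)=\emptyset$, that is, if $G$ is a pull-back from $Y$. Let
$G^\flat$ be the fiber of $G\to\pi^!\pi_!G$. Then $\pi_!G^\flat=0$, the cone of
$G^\flat\to G$ is null, and $G^\flat=0$ if and only if $G$ is null. We write
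$G\sim G'$ if $G^\flat\cong G'^\flat$. This is the same as being isomorphic modulo
null sheaves.

For $F\in D(Y_1\times Y_2\times\C)$ and $G\in D(Y_2\times Y_3\times\C)$, the
convolution $F*G$ is the $!$-direct image along $(w_2,t')$ of
$F(w_1,w_2,t-t')\otimes G(w_2,w_3,t')$. It is associative, and it is null if one
factor is. A {\em kernel} is an object of $D(X\times X\times\C)$. The unit kernel is
$\delta:=E_{\Delta\times\{0\}}$, where $\Delta$ is the diagonal, and the transpose
of a kernel is $F^t(x,x',t):=F(x',x,-t)$. Sheaves on $\C$ act centrally by
convolution in $t$.

For $c\in E^\times$, let $\kappa_c:=j_!L_c[1]$, where $L_c$ is the local system on
$\C^\times$ with monodromy $c$. We have $\kappa_1\sim E_{\{0\}}$ and
$\kappa_c*\kappa_{c'}\sim\kappa_{cc'}$. Let $G$ and $G_0$ be constructible on $\C$,
with $G_0$ lisse outside $0$. By the Thom--Sebastiani theorem, the vanishing cycles
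of $G*G_0$ at a point are the tensor product of those of $G$ at that point and those
of $G_0$ at $0$, compatibly with monodromy. If the latter have total dimension one,
then $G_0\sim\kappa_c[m]$ for some $c$ and $m$.

\section{Quantization of polynomial contact transformations}

\para
We identify $\{\tau\neq0\}\subset T^*(X\times\C)$ with $J\times\C^\times$ by writing
covectors as $\tau(dt+y\,dx)$. An element $\varphi\in\Ct(\C)$ acts on it through
$J$, and acts likewise in the presence of a parameter manifold. For an open subset
$B\subset\C^{2n}$, let $\Omega_B$ be defined by $(x,y)\in B$. A sheaf on
$X\times W\times\C$ is {\em $B$-negligible} if it is $\Omega_B$-negligible. For a
kernel this refers to the first factor $X$. Since $\Omega_B$ is invariant under
translation in $t$, Lemma \ref{param} gives
\begin{equation}\label{ideal}
 F\text{ is $B$-negligible}\ \Longrightarrow\ F*G\text{ is $B$-negligible for all }G.
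\end{equation}

Let $\Lambda_\varphi\subset T^*(X\times X\times\C)$ be the set of covectors
\begin{equation*}
 \tau(dt+y\,dx-y'dx')\ \text{ at }\ \bigl(x,x',h(x',y')\bigr),\qquad
 (x,y)=\bar\varphi(x',y'),\quad\tau\neq0.
\end{equation*}
It is a smooth irreducible conic Lagrangian, and
$\Lambda_\varphi=\varphi(\Lambda_\id)$. We say that a kernel $G$ is {\em of type
$\varphi$} if $\ms(G)=\Lambda_\varphi$ and the microlocal stalk of $G$ along
$\Lambda_\varphi$ has total dimension one.

\para
Let $I$ be an open interval containing $[0,1]$. Let $(\Theta_s)_{s\in I}$ be a real
homogeneous Hamiltonian isotopy of the complement of the zero section in
$T^*(X\times\C)$. By \cite[3.2, 3.7]{GKS}, there is a unique locally bounded sheaf
on $(X\times\C)^2\times I$ which is the unit at $s=0$, and whose microsupport
outside the zero section is the Lagrangian graph of the isotopy. On this graph
$-\sigma$ is the Hamiltonian. The slices of the sheaf are invertible, have
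one-dimensional microlocal stalks, and have support proper over each factor.

Assume that the Hamiltonian does not depend on $t$. Then $\tau$ is conserved, so by
\cite[5.4.5]{KS} the sheaf descends along $(t,t')\mapsto t-t'$ to a family of
kernels $K_s$. We call $K_1$ an {\em elementary kernel} with transformation
$\Theta_1$. By uniqueness, elementary kernels are stable under convolution. The
estimate for the composition of kernels, applied to $K_1$ and to its inverse, gives
\begin{equation}\label{egorov}
 \ms(K_1*G)=\Theta_1(\ms(G))\qquad\text{for all }G\in D(X\times W\times\C).
\end{equation}

\begin{dfn*}
A kernel $K$ {\em quantizes} $\varphi$ if, for every bounded open $B$, it is
isomorphic modulo $B$-negligible kernels to an elementary kernel $K_B$ whose
transformation $\Theta$ satisfies $\Theta^{-1}=\varphi^{-1}$ on $\Omega_B$.
\end{dfn*}

\begin{lem}\label{quant}
Let $K$ quantize $\varphi$, and let $K'$ quantize $\varphi'$. Then
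$\ms(K*G)=\varphi(\ms(G))$ for all $G$, the kernel $K$ is of type $\varphi$, and
$K*K'$ quantizes $\varphi\varphi'$.
\end{lem}
\begin{proof}
By (\ref{ideal}), $K*G$ and $K_B*G$ are isomorphic modulo $B$-negligible sheaves.
With (\ref{egorov}) this gives the first two claims. Put $B':=\bar\varphi^{-1}(B)$.
By (\ref{egorov}), $K_B*(-)$ takes $B'$-negligible sheaves to $B$-negligible ones.
Hence $K*K'$, $K_B*K'$ and $K_B*K'_{B'}$ are isomorphic modulo $B$-negligible
kernels.
\end{proof}

\begin{prop}\label{exist}
Every $\varphi\in\Ct(\C)$ is quantized by some kernel.
\end{prop}
\begin{proof}
We first join $\varphi$ to the identity. The elements with $\bar\varphi$ affine form
a connected Lie group acting transitively on $J$, so we may assume $\varphi(0)=0$.
Then $h$ vanishes to order two at $0$. Put $m_s(x,y,t):=(sx,sy,s^2t)$. The family
$m_s^{-1}\varphi m_s$ is polynomial in $s$, and its value at $s=0$ lies in that Lie
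group. Thus there is a smooth family $(\varphi_s)_{s\in\R}$ in $\Ct(\C)$ with
$\varphi_0=\id$ and $\varphi_1=\varphi$. Its action on $J\times\C^\times$ is
generated by a Hamiltonian $\mathrm{Re}(\tau g_s(x,y))$, where $g_s$ is the value of
$\alpha$ on the generating vector field.

Let $I:=(-1,2)$, let $B$ be a ball, and put $B':=\bar\varphi^{-1}(B)$. Choose a
compactly supported smooth function $\chi$ on $\C^{2n}$ which is $1$ near the
closure of $\bigcup_{s\in I}\bar\varphi_s(B')$. The function
$\chi\cdot\mathrm{Re}(\tau g_s)$ extends by zero to a smooth homogeneous function
outside the zero section. Its flow $\Theta_s$ is complete, because $\tau$ is
conserved, $(x,y)$ moves in a compact set, and $t$ has bounded speed. On
$\Omega_{B'}$ it agrees with $\varphi_s$. Let $K^\chi$ be the resulting elementary
kernel.

We claim that $K^\chi$ is independent of $\chi$ modulo $B$-negligible kernels. Let
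$\chi'$ be another choice, and let $L$ be the family of kernels attached to
$\Theta_s^{-1}\Theta'_s$, so that $K^{\chi'}\cong K^\chi*L_1$. This isotopy is the
identity on $\Omega_{B'}$, so its Hamiltonian vanishes there. By Lemma \ref{const},
$L_1$ and $L_0=\delta$ are isomorphic modulo $B'$-negligible kernels. Applying
$K^\chi*(-)$ proves the claim.

Now let $B_r$ be the ball of radius $r\geq1$, and choose $K^{(r)}$ for $B_r$ as
above. By \ref{facts}, every kernel $G$ has a functorial morphism $\Pi_rG\to G$ with
$B_r$-negligible cone, where $\Pi_r$ kills the $B_r$-negligible kernels. The claim
gives morphisms
\begin{equation*}
 \Pi_rK^{(r)}\cong\Pi_rK^{(r+1)}\cong\Pi_r\Pi_{r+1}K^{(r+1)}
 \longrightarrow\Pi_{r+1}K^{(r+1)}
\end{equation*}
with $B_r$-negligible cones. Let $K$ be their colimit. The cone of
$\Pi_rK^{(r)}\to K$ is a colimit of $B_r$-negligible kernels, so $K$ quantizes
$\varphi$.
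\end{proof}

\section{The perverse kernel}
The kernel just constructed is a priori unbounded, with arbitrary behavior along
$\tau=0$. In this section we show that the functor $G\mapsto G^\flat$ removes these
defects.

\begin{lem}\label{generic}
Let $Y$ be a smooth complex variety, and let $D\subset Y\times\C$ be closed and
finite \'etale over $Y$. Let $G\in D(Y\times\C)$ satisfy $\pi_!G=0$ and
$\ms(G)\subset T^*_D(Y\times\C)$. Then the cohomology sheaves of $G$ are locally
constant on $D$ and on its complement. If the microlocal stalks along $D$ have
finite total dimension, then $G$ is constructible.
\end{lem}
\begin{proof}
The question is local on $Y$. After a diffeomorphism over $Y$, which preserves
$\{\tau=0\}$, we may assume that $D=Y\times\{t_1,\dots,t_r\}$. Let
$\Omega\subset T^*Y$ be the complement of the zero section. Then $\tau=0$ on the
part of $\MS(G)$ above $\Omega$. By \ref{facts}, this persists after restricting $G$
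to the product of $Y$ and a real line in $\C$. Apply Lemma \ref{const} to
$\mathrm{Im}\,t$ and then to $\mathrm{Re}\,t$. We find that
$G|_{Y\times\{t\}}[-2]$ is isomorphic to $\pi_!G=0$ modulo $\Omega$-negligible
sheaves. Hence $G|_{Y\times\{t\}}$ is locally constant for every $t$. Outside $D$,
the sheaf $G$ is locally a pull-back from $Y$, and the first claim follows.

On a fiber $\{w\}\times\C$, the compactly supported cohomology is an iterated
extension of shifts of the general stalk and of the vanishing cycles at the $t_i$.
The latter are the microlocal stalks. Since that cohomology is zero, the second
claim follows.
\end{proof}

\begin{prop}\label{weak}Let $G$ be a kernel with $\ms(G)\subset\Lambda_\varphi$. Then the cohomology sheaves
of $G^\flat$ are locally constant along an algebraic stratification.
\end{prop}
\begin{proof}
Let $Y\subset X\times X$ be smooth, irreducible and locally closed, and let $i$ be
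the inclusion of $Y\times\C$. By noetherian induction, it suffices to apply Lemma
\ref{generic} to $i^{-1}G^\flat$ after shrinking $Y$. By base change
$\pi_!i^{-1}G^\flat=0$. By \cite[6.4.4]{KS},
$\MS(i^{-1}G^\flat)\subset i^\#\MS(G^\flat)$. A covector with $\tau\neq0$ can only
be a limit of covectors with $\tau\neq0$, so
\begin{equation*}
 \ms(i^{-1}G^\flat)\subset i^\#\overline{\Lambda}_\varphi.
\end{equation*}
The right hand side is conic and algebraic, being defined by a normal cone, and it
is isotropic by \cite[8.3.18]{KS}. So it lies in a finite union of conormal bundles
of smooth subvarieties. After shrinking $Y$, those subvarieties which contribute to
$\{\tau\neq0\}$ form a divisor which is finite \'etale over $Y$.
\end{proof}

\para\label{front}
The closure of $\Lambda_\varphi$ is the conormal variety of an irreducible
$\overline{D}\subset X\times X\times\C$. Let $\overline{Y}$ be the closure of
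$\pi(\overline{D})$. Since $\tau\neq0$ on $\Lambda_\varphi$, the map
$\overline{D}\to\overline{Y}$ is generically finite. Fix a smooth dense open
$Y\subset\overline{Y}$ over which it restricts to a finite \'etale map $D\to Y$. If
$\varphi$ is defined over $k\subset\C$, we take $Y$ defined over $k$.

If $G$ is of type $\varphi$, then $G^\flat$ is supported on $\overline{Y}\times\C$,
and is constructible on $Y\times\C$ by Lemma \ref{generic}. For $w\in Y$, the
vanishing cycles of $G|_{\{w\}\times\C}$ at a point of $D$ form a line. We say that
$G$ is {\em normalized} if the local monodromy acts trivially on this line. As $D$
is connected, this does not depend on the point.

\begin{lem}\label{extract}
Let $G$ be of type $\varphi$. Then $G\sim P[m]$ for a unique integer $m$ and a
unique irreducible algebraically constructible perverse sheaf $P$.
\end{lem}
\begin{proof}
Refine the stratification of Proposition \ref{weak} to a Whitney stratification.
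The complexes which are locally constant along it carry a perverse t-structure. The
microlocal stalk at a generic point of the conormal bundle of a stratum is t-exact
\cite[10.3.12]{KS}, and these functors detect the microsupport. All functors
involved have bounded amplitude, so this applies to unbounded complexes.

Among the conormal bundles not contained in $\{\tau=0\}$, only that of $D$ gives a
non-zero stalk for $G^\flat$, and this stalk is a line in some degree $-m$. Hence
the perverse truncations of $G^\flat$ below and above $-m$ are null. Put
$N:={}^pH^{-m}(G^\flat)$. Its restriction to $Y\times\C$ is constructible, and has
exactly one constituent which is not null. The intermediate extension $P$ of this
constituent is a subquotient $N_1/N_2$ of $N$. By exactness of the microlocal
stalks, $N_2$ and $N/N_1$ are null. So $G\sim P[m]$. Uniqueness holds because $P$ is
the only irreducible subquotient of the perverse cohomology of $G^\flat$ which is
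not null.
\end{proof}

\begin{thm}\label{kernel}
(i) For $\varphi\in\Ct(\C)$, there is a unique normalized irreducible perverse sheaf
$P_\varphi$ of type $\varphi$. It is obtained from the one for $E=\Q$ by extension
of scalars.

(ii) We have $\DD P_\varphi\cong P_\varphi$ and
$P_\varphi^t\cong P_{\varphi^{-1}}$.

(iii) We have $P_\varphi*P_{\varphi'}[-n]\sim P_{\varphi\varphi'}*\kappa_c$ with
$c=\pm1$.
\end{thm}
\begin{proof}
First, let $G$ be constructible with $\ms(G)\subset\Lambda_\id$. Then $G^\flat$ is
supported on $\Delta\times\C$, and is locally constant on $\Delta\times\{0\}$ and on
its complement by Lemma \ref{generic}. Since $\Delta$ is contractible,
$G\sim\delta*G_0$ for a sheaf $G_0$ on $\C$ which is lisse outside $0$.

Let $K$ and $K'$ quantize $\varphi$ and $\varphi^{-1}$. By Lemma \ref{extract} we
may take them constructible. Since $K*K'$ is of type $\id$, we get
$K*K'\sim\delta*\kappa_c[m]$. Let $Q$ be constructible of type $\varphi$. By Lemma
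\ref{quant}, $\ms(K'*Q)=\Lambda_\id$, so $K'*Q\sim\delta*G_0$. Therefore
\begin{equation*}
 Q\sim K*G_0*\kappa_{1/c}[-m].
\end{equation*}
Comparing vanishing cycles on $\{w\}\times\C$ for $w\in Y$, we see that those of
$G_0$ form a line. Thus $Q\sim K*\kappa_{c'}[m']$ for some $(c',m')$.

Conversely, each $K*\kappa_{c'}[m']$ is of type $\varphi$, by Lemma \ref{quant}
applied to $\delta*\kappa_{c'}$ and by \ref{conv}. Exactly one $c'$ makes it
normalized, and then exactly one $m'$ makes it equivalent to a perverse sheaf. With
Lemma \ref{extract}, this proves existence and uniqueness. An extension of scalars
of $P_\varphi$ has no null subobject or quotient, so it remains irreducible. This
proves (i). Since $\DD P_\varphi$ and $P_\varphi^t$ are normalized, of types
$\varphi$ and $\varphi^{-1}$, (ii) follows from uniqueness.

By Lemma \ref{quant} and the above,
$P_\varphi*P_{\varphi'}[-n]\sim P_{\varphi\varphi'}*\kappa_c[m]$ for some $c$ and
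$m$. Note that $P_\id=\delta[n]$. So convolution with $P:=P_\varphi$ is an
autoequivalence of constructible kernels modulo null ones. Its right adjoint is
$G\mapsto\DD(P^t*\DD G)$, which also preserves null kernels. Hence the unit
$\delta\to\DD(P^t*\DD P)$ has null cone, and
\begin{equation}\label{unit}
 P^t*\DD P\sim\DD\delta=\delta[2n].
\end{equation}
By (ii), the inverse of $P*(-)$ is therefore $P^t[-2n]*(-)$. The inverse is also the
right adjoint. Replacing $\varphi$ by $\varphi^{-1}$, we obtain
$\DD(P_\varphi*\DD G)\sim P_\varphi*G[-2n]$. For $G=P_{\varphi'}$ this says that
$P_\varphi*P_{\varphi'}[-n]$ is equivalent to its dual. Thus $m=-m$ and $c=c^{-1}$.
\end{proof}

\para\label{recog}
For classical $\varphi$, uniqueness shows that $P_\varphi$ is the constant perverse
sheaf on $\{x=g(x'),\,t=0\}$, on $\{x=x',\,t=f(x)\}$, or on $\{t=xx'\}$, where $g$
is the automorphism of $X$. In general $P_\varphi=\IC(S,\cL)$, where $S$ is $D$ or
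$(Y\times\C)\setminus D$, and $\cL$ is an absolutely irreducible $\Q$-local system.
In the second case, being normalized means that $\cL$ is unipotent around $D$. For a
perverse sheaf, the characteristic cycle records the microsupport and the dimensions
of the microlocal stalks. So Theorem \ref{kernel} gives the following.

\begin{cor*}
Let $\cL'$ be an irreducible $E$-local system on $S$, unipotent around $D$ if
$S\neq D$. If $\IC(S,\cL')$ and $P_\varphi$ have the same characteristic cycle on
$\{\tau\neq0\}$, then $\cL'\cong\cL\otimes E$.
\end{cor*}

Recall that the characteristic cycle is determined by the Euler characteristics of
the stalks, by a rule which is algebraic and hence compatible with automorphisms of
$\C$ \cite{Ken}.

\section{Reduction modulo $p$}

\para\label{spread}
Let $k\subset\C$ be a number field and $\varphi\in\Ct(k)$. For a finite place $v$,
let $\F_v$ be the residue field, $p$ its characteristic, and $V\subset\bar k$ a
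strict henselization of $\mathcal{O}_k$ at $v$. We choose models of all varieties
over some $\mathcal{O}_k[1/N]$. Below, the finite set of excluded places never
depends on $\ell$.

We use generic base change in the uniform form of \cite[\S3]{KL} and \cite{Or}.
Consider finitely many stratified varieties, and a fixed finite composite of the
operations $f^*$, $f_*$, $f_!$, $\otimes$, $\mathcal{H}om$ and truncations. Then
there is a stratification of the target with the following property, for almost all
$v$ and all $\ell\neq p$. The composite takes complexes over $V$ which are lisse
along the strata to complexes of the same kind, and commutes with restriction to the
two geometric fibers. We need two consequences.
\begin{enumerate}
 \item[(a)] For a lisse sheaf on $S_V$, the intermediate extensions of its two
 fibers are the fibers of one such complex. In particular their stalks have the same
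 Euler characteristics along each stratum.
 \item[(b)] An isomorphism between the geometric generic fibers of two such
 complexes induces one between their special fibers.
\end{enumerate}
Moreover, for almost all $v$, the specialization map
$\pi_1(S_{\bar k})\to\pi_1(S_V)\cong\pi_1^{\mathrm{tame}}(S_{\bar\F_v})$ is
surjective, and is an isomorphism on prime-to-$p$ quotients \cite[XIII]{SGA1}.

We also use companions. On a smooth variety over a finite field, a geometrically
irreducible lisse sheaf with determinant of finite order is pure of weight $0$. For
every $\ell\neq p$ and every $\iota$, there is a geometrically irreducible lisse
$\Qb_\ell$-sheaf with the same complex trace function \cite{Laf}, \cite{De3},
\cite{Dr}. Tameness and unipotence along a divisor pass to companions
\cite[9.8]{De1} (cf.\ \cite{EG}). By Gabber's theorem \cite{Fu}, the intermediate
extensions of companions have the same trace function, and so do their duals.

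\begin{prop}\label{reduction}
For almost all $v$ and all $\ell\neq p$, the local system $\cL\otimes\Qb_\ell$ comes
from a lisse sheaf on $S_V$. The intermediate extension of its special fiber
descends to a pure perverse sheaf $P_{\varphi,v}$ of weight $n$ over $\F_v$, unique
up to a constant twist. For any finite $\F/\F_v$, the line spanned by its trace
function on $\F^{2n+1}$ is independent of $\ell$ and $\iota$, and is defined over
$\Q$.
\end{prop}
\begin{proof}
Since $\pi_1(S(\C))$ is finitely generated, there is a prime $\ell_0$ such that
$\cL$ has a $\mathbb{Z}_{\ell_0}$-lattice. Let $\cL_0$ be the resulting lisse
$\Qb_{\ell_0}$-sheaf on $S_{\bar k}$. As $\Lambda_\varphi$ is defined over $k$, each
Galois conjugate of $\cL_0$ satisfies the hypotheses of Corollary \ref{recog}. So
$\cL_0$ is isomorphic to all its conjugates.

For almost all $v$, the monodromy group of $\cL_0$ has order prime to $p$. Then
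$\cL_0$ extends uniquely to $S_V$. Its special fiber is tame, irreducible and
invariant under Frobenius, so it has a Weil structure, unique up to a constant twist.
By \cite[1.3.4, 1.3.14]{De2}, a suitable twist is a lisse sheaf $\cL_{0,v}$ on
$S_{\F_v}$ with determinant of finite order.

Let $\cL'_v$ be its companion for a given $(\ell,\iota)$. Being tame, it extends
from $S_{\bar\F_v}$ to $S_V$. The generic fiber $\cL'$ is irreducible, and is
unipotent around $D$ if $S\neq D$. By Gabber's theorem, the stalks of $\IC(\cL'_v)$
and $\IC(\cL_{0,v})$ have the same Euler characteristics. By \ref{spread} (a), so do
those of $\IC(\cL')$ and $P_\varphi$. Corollary \ref{recog} gives
$\cL'\cong\cL\otimes\Qb_\ell$. We define $P_{\varphi,v}$ to be $\IC(\cL'_v)$,
twisted by a power of $\sqrt p$ so as to have weight $n$.

By construction, the line spanned by the trace function does not depend on
$(\ell,\iota)$. Varying $\iota$ shows that it is stable under $\mathrm{Aut}(\C)$, so
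it is defined over $\Q$.
\end{proof}

\para\label{heis}
Fix a finite extension $\F/\F_v$ and a non-trivial character $\psi$ of $\F$. We put
\begin{equation*}
 K_\varphi:=\pi_!\bigl(P_{\varphi,v}\otimes\cL_\psi(t)\bigr)[-n],\qquad
 \FF_\varphi(G):=K_\varphi\circ G.
\end{equation*}
Here $G$ is a complex on $X\times T$ for an affine variety $T$ over $\F$, and
$K\circ G$ is the $!$-direct image of $K(x,x')\otimes G(x',w)$ along $x'$. Let
$U_\varphi$ be the operator whose matrix is the trace function of $K_\varphi$.

We also need the translates of $G$ by the Heisenberg group. For a linear subspace
$M\subset\A^{2n}$, where $\A^{2n}$ has coordinates $(a,b)$, define a complex on
$X\times T\times M$ by
\begin{equation*}
 G_M:=G(x-a,w)\otimes\cL_\psi\bigl(b(x-a)\bigr)[\dim M].
\end{equation*}
The functor $G\mapsto G_M$ is t-exact and preserves irreducibility, and
$G_{\{0\}}=G$. By base change:
\begin{enumerate}
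 \item[(a)] $\FF_\varphi(G_{\A^{2n}})$ is the Fourier transform in $x'$ of
 $K_\varphi(x,x'+a)[n]\otimes G(x',w)$. The latter is the pull-back of
 $K_\varphi[n]\boxtimes G$ by a linear automorphism.
 \item[(b)] If $i\colon M'\hookrightarrow M$ is a hyperplane, then
 $\FF_\varphi(G_{M'})\cong i^*\FF_\varphi(G_M)[-1]$.
\end{enumerate}

\begin{thm}\label{mainl}
For $\ell\neq p$, the functors $\FF_\varphi$ have properties (i)--(iv) of the
Introduction, and (i) and (iii) hold with any parameter variety $T$. Moreover,
$K_\varphi[n]$ is a geometrically irreducible pure perverse sheaf.
\end{thm}
\begin{proof}
Property (iv) follows from \ref{recog}. The definitions of $G^\flat$, of $\sim$ and
of $*$ make sense over any base. By \ref{spread} (b), the equivalence of Theorem
\ref{kernel} (iii) holds over $\bar\F$ for almost all $v$. The functor
$\pi_!(-\otimes\cL_\psi(t))$ kills null sheaves and takes $*$ to $\circ$. It takes
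$\kappa_{\pm1}$ to a line in degree $0$. Hence
\begin{equation}\label{comp}
 K_\varphi\circ K_{\varphi'}\cong K_{\varphi\varphi'}\qquad\text{over }\bar\F.
\end{equation}
Since $K_\id$ is the constant sheaf on $\Delta$, the functor $\FF_\varphi$ is an
equivalence over $\bar\F$ with inverse $\FF_{\varphi^{-1}}$.

Let us prove t-exactness. By Artin's theorem, $K_\varphi[n]\in{}^pD^{\geq0}$.
External products and the Fourier transform are t-exact, and $i^*[-1]$ is left
t-exact for a hyperplane. By \ref{heis} (a) and (b), $\FF_\varphi$ is left t-exact.
So is its inverse. Since ${}^pD^{\leq0}$ is the left orthogonal of ${}^pD^{\geq1}$,
both are t-exact. Applying $\FF_\varphi$ to $K_\id[n]$ shows that $K_\varphi[n]$ is
perverse and geometrically irreducible. Therefore (\ref{comp}) holds over $\F$ up to
a constant twist. This proves (iii), and shows that $\FF_\varphi$ is an equivalence
over $\F$.

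Next, let $P:=P_{\varphi,v}$. The unit of adjunction used for (\ref{unit}) is
defined over $\F$, and its cone is null for the same reason as before. Dualizing and
transposing, we get
\begin{equation*}
 P'*P[-2n]\sim\delta,\qquad\text{where }P':=(\DD P)^t(-n).
\end{equation*}
The sheaf $P'$ is pure of weight $n$. By Gabber's theorem, its trace function is the
complex conjugate of that of $P^t$. Put $K':=\pi_!(P'\otimes\cL_\psi(t))[-n]$. Then
$K'\circ K_\varphi$ is the constant sheaf on $\Delta$, and the trace function of
$K'$ is the matrix of $U_\varphi^*$. Thus $U_\varphi$ is unitary. The rest of (ii)
follows from Proposition \ref{reduction}.

Finally, $K_\varphi$ and $K'$ have weights $\leq0$ by \cite{De2}. So $\FF_\varphi$
and its inverse preserve complexes of weights $\leq w$. A complex $G$ has weights
$\geq w$ if and only if $R\mathrm{Hom}_{\bar\F}(G',G)$ has weights $\geq w$ for all
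$G'$ of weights $\leq0$. Indeed, one direction is \cite[5.1.14]{BBD}, and for the
other we take skyscraper sheaves. Hence $\FF_\varphi$ also preserves weights
$\geq w$. This completes (i), and shows that $K_\varphi$ is pure.
\end{proof}

\section{Application: Transforms of arithmetic $\mathscr{D}$-modules}
Companions give a $p$-adic kernel with the right trace function. This alone does not
show that it is invertible, since trace functions do not see cancellation between
cohomological degrees. We use \ref{heis} to break the transform into steps in which
no cancellation can occur.

\para\label{padic}
By a {\em module} we mean an overholonomic arithmetic $\mathscr{D}$-module with
Frobenius structure and $\Qb_p$-coefficients on an affine variety over $\F$. We use
the following results of \cite{AC} and \cite{Ab2}. Modules have finite length, and
form the heart of a t-structure on a category with six operations, base change, and
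the projection and trace formulas. External products, shifted smooth pull-backs and
twists by the Dwork isocrystal are t-exact, and Artin's theorem holds for affine
morphisms. Irreducible modules are intermediate extensions of irreducible
overconvergent $F$-isocrystals, and their trace functions are linearly independent.

Companions exist in both directions \cite{Ab2}, \cite{AE}, \cite{Ke}, and are
compatible with intermediate extension \cite[4.3.11]{AC}. So equality of trace
functions gives a bijection, preserving weights, between irreducible modules and
irreducible perverse Weil sheaves. Theorem \ref{mainl} applies to the latter, as
they are constant twists of \'etale ones. In particular, {\em a module having the
trace function of an irreducible perverse sheaf is irreducible, and no module has
the negative of such a function as its trace function}.

\begin{lem}\label{transfer}
Let $\mathscr{M}$ be an irreducible module with companion $G$.

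(i) Let $i$ be the inclusion of a principal hypersurface. If $i^*G[-1]$ is an
irreducible perverse sheaf, then $i^+\mathscr{M}[-1]$ is its companion module.

(ii) Let $q\colon T\times\A^1\to T$ be the projection. If $q_!G$ is an irreducible
perverse sheaf, then $q_!\mathscr{M}$ is its companion module.
\end{lem}
\begin{proof}
In both cases the complex has the right trace function, and lies in degrees $0$ and
$1$ by Artin's theorem and adjunction. By \ref{padic}, it suffices to show that its
$\mathscr{H}^1$ vanishes.

In (i), $\mathscr{H}^1$ is the largest quotient of $\mathscr{M}$ supported on the
hypersurface. If it is non-zero, then it is $\mathscr{M}$, and the complex is
concentrated in degree $1$. Its trace function then has the wrong sign.

In (ii), suppose $\mathscr{H}^1\neq0$. By adjunction, $\mathscr{M}$ has a non-zero
map to $q^+\mathscr{N}[1]$ for some irreducible module $\mathscr{N}$. The module
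$q^+\mathscr{N}[1]$ is irreducible by \ref{padic}, so this map is an isomorphism.
Then $q_!\mathscr{M}$ is concentrated in degree $1$, which is again impossible.
\end{proof}

\para
Let $\mathscr{K}_\varphi[n]$ be the companion of $K_\varphi[n]$. For a complex
$\mathscr{M}$ on $X\times T$, put
$\FF_\varphi(\mathscr{M}):=\mathscr{K}_\varphi\circ\mathscr{M}$.

\begin{thm}\label{mainp}
If $\mathscr{M}$ is an irreducible module with companion $G$, then
$\FF_\varphi(\mathscr{M})$ is an irreducible module with companion $\FF_\varphi(G)$.
Properties (i)--(iv) of the Introduction hold for $\ell=p$.
\end{thm}
\begin{proof}
The constructions and isomorphisms of \ref{heis} apply to modules, with the Dwork
isocrystal in place of $\cL_\psi$. Since $K_\varphi[n]$ is geometrically
irreducible, $K_\varphi[n]\boxtimes G$ is irreducible, and
$\mathscr{K}_\varphi[n]\boxtimes\mathscr{M}$ is its companion.

Perform the Fourier transform of \ref{heis} (a) one variable at a time. Each step is
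a smooth pull-back and a twist, followed by a functor $q_!$. On the $\ell$-adic side
each step gives an irreducible perverse sheaf \cite{Lau}. By Lemma \ref{transfer}
(ii), $\FF_\varphi(\mathscr{M}_{\A^{2n}})$ is the companion of
$\FF_\varphi(G_{\A^{2n}})$.

Now choose a complete flag in $\A^{2n}$. For each member $M$, Theorem \ref{mainl}
with parameter variety $T\times M$ shows that $\FF_\varphi(G_M)$ is an irreducible
perverse sheaf. By \ref{heis} (b), Lemma \ref{transfer} (i) and descending
induction, $\FF_\varphi(\mathscr{M}_M)$ is its companion. For $M=\{0\}$ this is the
first claim.

It follows that $\FF_\varphi$ is t-exact and preserves weights. Properties (ii) and
(iv) follow from the $\ell$-adic case. Take $T=X$ and
$\mathscr{M}=\mathscr{K}_{\varphi'}[n]$. Then
$\mathscr{K}_\varphi\circ\mathscr{K}_{\varphi'}[n]$ is irreducible, and has the
trace function of a constant twist of $\mathscr{K}_{\varphi\varphi'}[n]$. So the two
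are isomorphic, which is (iii). Taking $\varphi'=\varphi^{-1}$, in both orders,
shows that $\FF_\varphi$ is an equivalence.
\end{proof}

\end{document}
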